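\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\bone}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\hfill\ensuremath{\Box}}
\numberwithin{equation}{section}

\title[Singular interaction through hitting times]{Particle systems with singular interaction through hitting times: a sharp condition for global uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

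\begin{document}

\begin{abstract}
We study the mean-field limit of a banking system in which the logarithmic asset values of the surviving banks are lowered by a function $f$ of the fraction of banks in default. For logarithmic $f$, Nadtochiy and Shkolnikov proved uniqueness of the limit locally in time, for regular initial densities. We prove uniqueness for all times and all initial laws, and deduce propagation of chaos through systemic events. This is a special case of results for general $f$. If $f$ is merely continuous and non-decreasing, physical solutions cannot branch at a positive time. They cannot branch at time zero either if $f$ is convex, or concave, or has a positive derivative satisfying Osgood's condition. The last condition is sharp: for every non-Osgood modulus of continuity we construct an example with two physical solutions. Uniqueness can also fail for a strictly increasing $f\in C^\infty$ whose derivative vanishes only at zero.
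\end{abstract}

\maketitle

\section{Introduction}

When a bank fails, its creditors take losses, and some of them may fail in turn. Nadtochiy and Shkolnikov \cite{NS19} described this mechanism by Brownian particles which are absorbed at zero, each absorption pushing the survivors down. In a large system, the logarithmic asset value of a typical bank follows, until it reaches zero, the process
\begin{equation}\label{eq:intro}
Y_0+\alpha t+\sigma B_t-f(L_t),
\end{equation}
where $L_t$ is the probability of default by time $t$ and $f(\ell)=-C\log(1-\ell)$. The jumps of $L$ are the \emph{systemic events}. The equation does not determine their sizes, and the relevant solutions are the \emph{physical} ones, a notion that comes from work on neuronal networks \cite{DIRTa}, \cite{DIRTb}. It is shown in \cite{NS19} that the limit points of the finite systems are physical solutions. Uniqueness is proved there for initial densities in $W^1_2$ that vanish at zero, within a class of regular solutions, and only as long as the derivative of $f(L)$ is square integrable. In particular, it does not extend past the first systemic event. Uniqueness in general is left as an open problem.

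\medskip

Most of the later progress concerns linear $f$ and $\alpha=0$, in which case \eqref{eq:intro} is the supercooled Stefan problem. After the local results of \cite{HLS} and \cite{LS20}, Delarue, Nadtochiy and Shkolnikov \cite{DNS} proved global uniqueness for bounded initial densities that change monotonicity finitely often on compact sets. Some oscillating densities are treated in \cite{MS}. Munoz \cite{Mu} showed that short-time uniqueness implies global uniqueness. Blore and Hambly \cite{BH} obtained uniqueness for bounded densities when the jumps of the minimal solution, introduced in \cite{CRS}, do not accumulate at time zero.

For non-linear $f$ less is known. Existence of solutions and criteria for jumps are studied in \cite{NS20}. Ledger and S{\o}jmark \cite{LS20} proved uniqueness as long as the Lipschitz constant of $f$ times the supremum of the initial density is less than one, a condition which excludes jumps. Uniqueness for the logarithmic model is listed as open in \cite{BGTZ}.

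\medskip

In this paper we settle the problem for the logarithmic model, with no assumption on the initial law, and we determine how much regularity of $f$ such a result requires. It turns out that positive times and time zero behave differently. Two physical solutions that agree for a while agree forever, whatever the continuous non-decreasing function $f$. At time zero the regularity of $f$ matters. Among functions with a positive derivative, the moduli of continuity of $f'$ that guarantee uniqueness for all initial laws are exactly those that satisfy Osgood's condition. Thus, uniqueness holds in the class $C^{1,1}$, and it fails in every class $C^{1,\gamma}$ with $\gamma<1$.

\medskip

The proofs require no regularity theory for $L$. We work with the inverse function of $L$, which is continuous even if $L$ jumps. For linear $f$ this is the freezing time studied in \cite{Mu}. That paper also uses the time integral of the density, a classical device for Stefan problems, and proves an upper bound on the time derivative of the density, of which Lemma \ref{le:density} is a finite-difference relative. The exponential test functions in Section \ref{se:positive} are those of the transform method in \cite{BH}. The main new steps are a comparison principle for the inverse functions (Proposition \ref{pr:comp}), a flux estimate in the region between two solutions (Proposition \ref{pr:flux}), and the examples in Section \ref{se:examples}.

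\section{Main results}

Fix $\alpha\in\RR$, $\sigma>0$ and a probability measure $\nu$ on $(0,\infty)$. Let
\[
Z_t=Y_0+\alpha t+\sigma B_t,\quad t\ge0,
\]
where $Y_0$ has law $\nu$ and $B$ is an independent standard Brownian motion. A \emph{feedback function} is a continuous non-decreasing map $f:[0,1]\to[0,\infty]$ that is finite on $[0,1)$ and has $f(0)=0$.

\medskip

The system of $N$ banks is built from independent copies $Z^1,Z^2,\ldots$ of $Z$. Write $\tau^{i,N}$ for the default time of bank $i$ and $L^N_t$ for the fraction of banks with $\tau^{i,N}\le t$. Before default, the logarithmic asset value of bank $i$ is $Z^i_t-f(L^N_t)$. The process $L^N$ starts from $0$ and changes only at times $t$ when a surviving bank has $Z^i_t=f(L^N_{t-})$. At such a time the cascade stops at the first level where it can:
\begin{equation}\label{eq:cascade}
\begin{split}
&L^N_t=\min\big\{\ell\in\{0,\tfrac1N,\ldots,1\}:\ \ell\ge L^N_{t-},\ \Psi^N_t(\ell)\le\ell\big\},\\
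&\Psi^N_t(\ell):=\tfrac1N\,\big|\{i\le N:\ \tau^{i,N}<t\ \text{ or }\ Z^i_t\le f(\ell)\}\big|.
\end{split}
\end{equation}
All surviving banks with $Z^i_t\le f(L^N_t)$ then default. For $f(\ell)=-C\log(1-\ell)$ this is the system of \cite{NS19}. Its limit is described by the following definition.

\begin{definition}\label{def:phys}
Let $T\in(0,\infty]$. A non-decreasing right-continuous $L:[0,T)\to[0,1]$ is a \emph{solution on $[0,T)$} if
\begin{equation}\label{eq:MV}
L_t=\PP(\tau\le t),\;\;t\in[0,T),\qquad \tau=\inf\{t\in[0,T):\,Z_t\le f(L_t)\}.
\end{equation}
Given a solution, set $L_{0-}=0$ and
\begin{equation}\label{eq:Lstar}
\Psi_t(\ell)=\PP\big(\tau<t\ \text{ or }\ Z_t\le f(\ell)\big),\qquad
L^*_t=1\wedge\inf\{\ell\in(L_{t-},1]:\,\Psi_t(\ell)<\ell\}.
\end{equation}
The solution is \emph{physical} if $L_t\le L^*_t$ for all $t\in[0,T)$. If no interval is mentioned, $T=\infty$.
\end{definition}

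Thus, $L$ is physical if and only if $\Psi_t(\ell)\ge\ell$ whenever $L_{t-}<\ell<L_t$. The number $L^*_0$ depends only on $f$ and $\nu$.

\begin{rmk}
In the logarithmic case, the quantities of \cite[Definition 2.1]{NS19} are $\Lambda_t=-f(L_t)$ and $F_t(\overline D_t)=f(L^*_t)-f(L_{t-})$. Hence a physical solution in the sense of that paper is a physical solution in our sense before the time $\overline\tau^0$ at which $L$ reaches $1$. We impose the jump condition at $\overline\tau^0$ as well, since otherwise all banks could be declared in default at an arbitrary time. Many authors require the equality $L_t=L^*_t$, see \cite{LS20}. Our uniqueness results assume only the inequality, and our counterexamples satisfy the equality.
\end{rmk}

For all $f$ and $\nu$ there is a smallest solution $\ul L$, and it is physical (Lemma \ref{le:exist}). We say that \emph{uniqueness holds} if, for every $T\in(0,\infty]$, the only physical solution on $[0,T)$ is the restriction of $\ul L$.

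A \emph{modulus} is a continuous concave non-decreasing function $\omega$ on $[0,\infty)$ that vanishes at $0$ and nowhere else. A function $h$ is \emph{$\omega$-continuous} if $|h(x)-h(y)|\le c\,\omega(|x-y|)$ for some constant $c$. The modulus is \emph{Osgood} if
\begin{equation}\label{eq:osgood}
\int_0^1\frac{\dd r}{\omega(r)}=\infty.
\end{equation}

\begin{theorem}\label{th:unique}
Suppose that for each $\ell\in[0,1)$ there is an $\ell'\in(\ell,1)$ such that, on $[\ell,\ell']$, the feedback function $f$ has one of the following properties:
\begin{enumerate}[(i)]
\item it is convex;
\item it is concave;
\item it is $C^1$, and $f'$ is positive and $\omega$-continuous for an Osgood modulus $\omega$.
\end{enumerate}
Then uniqueness holds for all $\nu$, $\alpha$ and $\sigma$. Moreover, every solution has $L_0\ge L^*_0$.
\end{theorem}

The function $-C\log(1-\ell)$ is convex for every $C\ge0$. Therefore, Theorem \ref{th:unique} removes from the uniqueness assertion of \cite[Theorem 2.6]{NS19} the restrictions on the time interval, on the initial law and on the class of solutions. It also covers linear and piecewise linear feedback, all powers $\ell^p$ with $p>0$, and every $f$ that is real analytic on $[0,1)$. The proof uses the hypothesis only at $\ell=\ul L_0$. The reason is the next result, in which $f$ is arbitrary.

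\begin{theorem}\label{th:nobranch}
Let $f$ be any feedback function.
\begin{enumerate}[(a)]
\item Two physical solutions on $[0,T)$ that agree on $[0,t_0)$ for some $t_0>0$ are equal.
\item Every solution satisfies $L_t\ge L^*_t$ for $t>0$. Hence, physical solutions satisfy $L_t=L^*_t$ for $t>0$.
\item Uniqueness holds if $\nu$ vanishes in a neighborhood of $0$. It also holds if, near $0$, $f$ is Lipschitz with constant $K$ and $\nu$ has a density bounded by $\kappa$, with $K\kappa<1$.
\end{enumerate}
\end{theorem}

For linear $f$, $\alpha=0$ and absolutely continuous $\nu$, part (a) is due to Munoz \cite{Mu}, whose proof relies on \cite{DNS}. Part (b) extends \cite[Proposition 1.2]{HLS}. In the logarithmic case it shows, together with Theorem \ref{th:unique} for $t=0$, that one can take $c^*=1$ in \cite[Theorem 2.4]{NS19}, as conjectured there (see also the related criteria in \cite{NS20}). Indeed, if the conditional density of $Z_t-f(L_{t-})$ given $\{\tau\ge t\}$ is at least $1/C$ near $0$, then for $\ell$ slightly larger than $L_{t-}$,
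\[
\Psi_t(\ell)\ge L_{t-}+(1-L_{t-})\log\frac{1-L_{t-}}{1-\ell}\ge\ell,
\]
so that $L_t\ge L^*_t>L_{t-}$.

\medskip

In view of Theorem \ref{th:nobranch}, one might expect uniqueness for all $f$ and $\nu$. This is false.

\begin{theorem}\label{th:sharp}
Fix any $\alpha\in\RR$ and $\sigma>0$. In each of the following classes there is a pair $(f,\nu)$ with two distinct physical solutions, both of which satisfy $L_0=0$ and $L_t=L^*_t$ for all $t\ge0$.
\begin{enumerate}[(a)]
\item $f\in C^1([0,1])$, $f'$ is positive and $\omega$-continuous for an arbitrary prescribed modulus $\omega$ that is not Osgood, and $\nu$ has a continuous compactly supported density on $[0,\infty)$.
\item $f\in C^\infty([0,1])$, $f'>0$ on $(0,1]$, and $\nu$ has a density.
\end{enumerate}
\end{theorem}

Theorems \ref{th:unique} and \ref{th:sharp}(a) give an exact criterion: \emph{uniqueness holds for all $\nu$ and all $f$ with a positive $\omega$-continuous derivative if and only if $\omega$ satisfies \eqref{eq:osgood}.} Part (b) shows that the positivity of $f'$ cannot be dropped from (iii).

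\medskip

Finally, uniqueness turns the subsequential convergence in \cite[Theorem 2.3]{NS19} into propagation of chaos. We prove this directly, for arbitrary $f$ and $\nu$.

\begin{theorem}\label{th:chaos}
Suppose that uniqueness holds, and let $L$ and $\tau$ be the physical solution and its default time. Then, almost surely:
\begin{enumerate}[(a)]
\item $L^N_t\to L_t$ at every continuity point $t>0$ of $L$;
\item $\frac1N\sum_{i=1}^N\delta_{(Z^i,\tau^{i,N})}$ converges weakly to the law of $(Z,\tau)$ on $C([0,\infty))\times[0,\infty]$;
\item $\tau^{i,N}\to\inf\{t\ge0:Z^i_t\le f(L_t)\}$ for every $i$.
\end{enumerate}
\end{theorem}

The paper is organized as follows. Section \ref{se:prelim} constructs physical solutions and introduces their inverse functions. Theorem \ref{th:nobranch} is proved in Section \ref{se:positive}, and Theorem \ref{th:unique} in Section \ref{se:zero}. Section \ref{se:examples} contains the examples of Theorem \ref{th:sharp}, and Section \ref{se:particles} the proof of Theorem \ref{th:chaos}.

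\section{Barriers and inverse loss functions}\label{se:prelim}

After a linear change of time we may assume that $\sigma=1$. We write $\beta_t=\alpha t+B_t$.

A \emph{barrier} is a non-decreasing right-continuous function $b:[0,\infty)\to[0,\infty]$, and we set $\tau^b=\inf\{t\ge0:Z_t\le b_t\}$. The infimum is attained when it is finite. If $t>0$ and $\PP(Y_0>b_0)>0$, then
\begin{equation}\label{eq:support}
\PP(\tau^b>t,\,Z_t\in I)>0\quad\text{for every non-empty open interval }I\subset(b_t,\infty).
\end{equation}
Indeed, from any point above $b_0$ there is a continuous path that stays at a positive distance above $b$ on $[0,t]$ and ends in $I$, and the Wiener measure has full support.

Part (a) of the first lemma is known for linear $f$ from \cite{CRS}. Tarski's argument is used for this purpose in \cite{LS24}.

\begin{lemma}\label{le:exist}
\begin{enumerate}[(a)]
\item There is a physical solution $\ul L$ with the following property. If a barrier $b$ satisfies $f(\PP(\tau^b\le t))\le b_t$ on $[0,T)$, then $\ul L_t\le\PP(\tau^b\le t)$, and hence $f(\ul L_t)\le b_t$, on $[0,T)$. In particular, $\ul L\le L$ for every solution $L$ on $[0,T)$.
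\item Let $T\in(0,\infty)$. If a barrier $a$ satisfies $a_0\le f(L^*_0)$ and $a_t\le f(\PP(\tau^a<t))$ for $t\in(0,T]$, then there is a physical solution $L$ with $f(L)\ge a$ on $[0,T]$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} We begin with (b). Replacing $a_t$ by $a_{t\wedge T}$, we may assume that the inequality holds for all $t>0$. The set of non-decreasing right-continuous functions from $[0,\infty)$ to $[0,1]$ is closed under pointwise infima, and
\[
\mathcal T[L]_t:=\PP\big(\tau^{f(L)\vee a}\le t\big)
\]
is an order-preserving map of this set into itself. Let $L$ be the infimum of all $L'$ with $\mathcal T[L']\le L'$. Then $\mathcal T[L]\le L$. Hence $\mathcal T[L]$ is one of the functions $L'$, and $\mathcal T[L]=L$.

For $t>0$ we have $L_{t-}\ge\PP(\tau^a<t)$, so that $f(L_{t-})\ge a_t$. By right-continuity, $f(L)\ge a$ everywhere, and $L$ is a solution.

Suppose that $\Psi_t(\ell)<\ell$ for some $t$ and $\ell\in(L_{t-},L_t)$. Then $a_t\le f(\ell)$; for $t=0$ this follows from $\ell\ge L^*_0$. Consequently $\mathcal T[L\wedge\ell]_t=\Psi_t(\ell)<\ell$, and by right-continuity $\mathcal T[L\wedge\ell]\le L\wedge\ell$ on some interval $[0,t+\eps)$. The function $L'$ equal to $L\wedge\ell$ on this interval and to $1$ afterwards satisfies $\mathcal T[L']\le L'$ and $L'_t<L_t$. This contradiction shows that $L$ is physical.

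For (a), let $\ul L$ be the solution obtained from $a\equiv0$. Given $b$, the function $L'$ equal to $\PP(\tau^b\le t)$ for $t<T$ and to $1$ afterwards satisfies $\mathcal T[L']\le L'$. Hence $\ul L\le L'$. \ep

\medskip

Next, we use the loss level as the independent variable. A \emph{clock} on $[0,\ell_1]$, $\ell_1<1$, is a continuous non-decreasing function $s$ with $s(0)=0$. We associate with it
\begin{equation}\label{eq:clock}
\begin{split}
&\theta^s=\inf\{\ell\in[0,\ell_1]:\,Z_{s(\ell)}\le f(\ell)\},\qquad G_s(\ell)=\PP(\theta^s\le\ell),\\
&\mu^s_\ell(\dd z)=\PP(\theta^s>\ell,\,Z_{s(\ell)}\in\dd z),\qquad
b^{s,\ell}_t=f\big(\max\{k\le\ell:\,s(k)\le t\}\big),
\end{split}
\end{equation}
with $\inf\emptyset=\infty$. Since $s$ maps $[0,\ell]$ onto $[0,s(\ell)]$,
\begin{equation}\label{eq:clockbar}
\{\theta^s\le\ell\}=\{\tau^b\le s(\ell)\}\quad\text{for the barrier }b=b^{s,\ell}.
\end{equation}
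We call $\ell>0$ a \emph{point of increase} of $s$ if $s(k)<s(\ell)$ for all $k<\ell$.

\begin{lemma}\label{le:clock}
A solution $L$ on $[0,T)$ is strictly increasing until it reaches $1$. Its inverse $s(\ell):=\inf\{t\ge0:L_t\ge\ell\}$ is a clock on $[0,\ell_1]$ for every $\ell_1<L_{T-}$. We have $G_s(\ell)=\ell$ unless $s$ is constant in a neighborhood of $\ell$. If $L$ is physical, then $G_s(\ell)\ge\ell$ for all $\ell$.
\end{lemma}

\noindent\textbf{Proof.} If $L_t<1$ and $t'>t$, then $L_{t'}-L_t\ge\PP(\tau>t,\,Z_{t'}\le0)>0$. This also gives the continuity of $s$.

Let $t=s(\ell)$. Then $L_{t-}\le\ell\le L_t$ and $b^{s,\ell}=f(L\wedge\ell)$, so that $G_s(\ell)=\Psi_t(\ell)$ by \eqref{eq:clockbar}. Clearly $\Psi_t(L_t)=L_t$. Also $\Psi_t(L_{t-})=L_{t-}$, because $Z_t\ge f(L_{t-})$ on $\{\tau\ge t\}$ and equality has probability zero. In the remaining case, $L_{t-}<\ell<L_t$, the clock is constant near $\ell$, and $\Psi_t(\ell)\ge\ell$ if $L$ is physical. \ep

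\medskip

We denote the clock of $\ul L$ by $\ul s$ and the associated default time by $\ul\tau$.

\section{Comparison at positive times}\label{se:positive}

Parts (a) and (b) of Theorem \ref{th:nobranch} are consequences of the following comparison principle.

\begin{proposition}\label{pr:comp}
Let $s$, $\wh s$ be clocks on $[0,\ell_1]$ with $G_s(\ell_1)<1$, and let $\ell_0\in(0,\ell_1)$ satisfy $s(\ell_0)>0$. Suppose that $\wh s\le s$ on $[0,\ell_0]$, and that $G_{\wh s}(\ell)\le G_s(\ell)$ at every point of increase $\ell\in(\ell_0,\ell_1]$ of $\wh s$. Then $\wh s\le s$ on $[0,\ell_1]$.
\end{proposition}

Its proof rests on the fact that a small delay of the clock cannot raise the density of the survivors by much.

\begin{lemma}\label{le:density}
Let $s$, $\delta$ be clocks on $[0,\ell_1]$, with $t_0:=s(\ell_0)>0$ and $\delta(\ell_0)=0$ for some $\ell_0<\ell_1$. Then there is a $K<\infty$ such that
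\begin{equation}\label{eq:density}
\mu^{s+\delta}_\ell(\dd z)\le\mu^s_\ell(\dd z)+K\delta(\ell)\,\dd z,\quad\ell\in[\ell_0,\ell_1].
\end{equation}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{le:density}.} Put $\eps=\delta(\ell)$, $b=b^{s,\ell}$, $\wt b=b^{s+\delta,\ell}$ and $\tau=\tau^b$. On $[0,t_0)$ the two barriers coincide and do not depend on $\ell$. By Fubini's theorem we can fix, independently of $\ell$, a time $t_1\in(0,t_0)$ with $\PP(\tau=t_1)=0$ and
\begin{equation}\label{eq:goodtime}
\EE\big[(t_1-\tau)^{-1/2}\,\bone_{\{\tau<t_1\}}\big]<\infty.
\end{equation}
The constants $c$ below do not depend on $\ell$. Let $p_t$ be the density of $\beta_t$. By the strong Markov property, for $e\ge0$ the measure $\PP(\tau>t_1,\,Z_{t_1+e}\in\dd w)$ has the density
\[
m_e(w)=\EE\big[p_{t_1+e}(w-Y_0)\big]-\EE\big[p_{t_1+e-\tau}(w-Z_\tau)\,\bone_{\{\tau<t_1\}}\big].
\]
Let $\chi(w)=1\wedge(w-b_{t_1})^+$. On $\{\tau<t_1\}$ we have $Z_\tau\le b_{t_1}$, and so $\chi(w)\le|w-Z_\tau|$. For $t$ in a bounded interval, the Gaussian kernel satisfies
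\[
\int_\RR|\partial_tp_t(w)|\,\dd w\le c\,t^{-1},\qquad\int_\RR|w|\,|\partial_tp_t(w)|\,\dd w\le c\,t^{-1/2}.
\]
Apply the first bound to the first term of $m_e$, and the second bound and \eqref{eq:goodtime} to the second term. Integration over $e\in[0,\eps]$ gives
\begin{equation}\label{eq:weighted}
\int_\RR\chi(w)\,|m_\eps(w)-m_0(w)|\,\dd w\le c\,\eps.
\end{equation}

Now consider the kernel
\[
\mathcal K(w,\dd z)=\PP\big(w+\beta_{u-t_1}>b_u\text{ for all }u\in[t_1,s(\ell)],\ \ w+\beta_{s(\ell)-t_1}\in\dd z\big).
\]
A path counted here stays above $b_{t_1}$ during the first $(t_0-t_1)/2$ units of time. This has probability at most $c\chi(w)$, because the running minimum of $\beta$ at a fixed positive time has a bounded density. The remaining increment is independent and Gaussian, with variance at least $(t_0-t_1)/2$. Hence
\begin{equation}\label{eq:kernel}
\mathcal K(w,\dd z)\le c\,\chi(w)\,\dd z.
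\end{equation}

By \eqref{eq:clockbar}, $\mu^s_\ell=\int m_0(w)\mathcal K(w,\cdot)\,\dd w$. Since $\delta\le\eps$ on $[0,\ell]$, we have $\wt b_{u+\eps}\ge b_u$ for all $u$. Ignoring the barrier $\wt b$ during $(t_1,t_1+\eps)$, we obtain $\mu^{s+\delta}_\ell\le\int m_\eps(w)\mathcal K(w,\cdot)\,\dd w$. The claim follows from \eqref{eq:weighted} and \eqref{eq:kernel}. \ep

\medskip

\noindent\textbf{Proof of Proposition \ref{pr:comp}. Step 1.} Let $\delta(\ell)=\max_{k\le\ell}(\wh s(k)-s(k))$. This is a clock that vanishes on $[0,\ell_0]$. Suppose that $\delta(\ell_1)>0$. After increasing $\ell_0$ we may assume that $\delta>0$ on $(\ell_0,\ell_1]$. Put
\[
t_0=s(\ell_0),\qquad\wt s=s+\delta,\qquad\Gamma=G_{\wt s}-G_s,
\]
and let $K$ be the constant of Lemma \ref{le:density}. We claim that, for $\ell\in(\ell_0,\ell_1]$,
\begin{equation}\label{eq:Gamma}
\Gamma(\ell)\le K\delta(\ell)\,\eta(\ell),\qquad
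\eta(\ell):=f(\ell)-f(\ell_0)+\EE\Big[\max_{t\le s(\ell)-t_0}(-\beta_t)\Big].
\end{equation}

Let $k\in(\ell_0,\ell]$ be the first point with $\delta(k)=\delta(\ell)$. The function $\wh s-s$ equals $\delta(k)$ at $k$ and is strictly smaller before $k$. Hence $k$ is a point of increase of $\wh s$. Moreover, $\wt s\ge\wh s$, with equality at $k$. By \eqref{eq:clockbar} and the hypothesis,
\[
G_{\wt s}(k)\le G_{\wh s}(k)\le G_s(k),
\]
that is, $\Gamma(k)\le0$. On $[k,\ell]$ the clocks $s$ and $\wt s$ have the same increments. The Markov property therefore gives
\begin{gather*}
\Gamma(\ell)=\Gamma(k)+\int_{(f(k),\infty)}\phi\;\dd\big(\mu^{\wt s}_k-\mu^s_k\big),\\
\phi(z):=\PP\big(z+\beta_{s(j)-s(k)}\le f(j)\text{ for some }j\in[k,\ell]\big).
\end{gather*}
Since $\int_{f(k)}^\infty\phi(z)\,\dd z\le\eta(\ell)$, the claim follows from \eqref{eq:density}.

\medskip

\noindent\textbf{Step 2.} Take $\lambda>1\vee2\alpha$, so that $\gamma:=\lambda^2/2-\alpha\lambda>0$. The process $X_\ell=Z_{s(\ell)}-f(\ell)$ is a continuous semimartingale with quadratic variation $s$. It starts from $Y_0>0$ and first hits $0$ at $\theta^s$. Define
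\[
U(\ell)=\EE\big[e^{-\lambda X_\ell}\bone_{\{\theta^s>\ell\}}\big],\qquad
J(\ell)=\EE\big[e^{-\lambda X_{\ell\wedge\theta^s}}\big]=U(\ell)+G_s(\ell),
\]
and define $\wt U$, $\wt J$ in the same way from $\wt s$. With the continuous non-decreasing function $A(\ell)=\lambda(f(\ell)-f(\ell_0))+\gamma(s(\ell)-t_0)$, It\^o's formula yields
\[
\dd J=U\,\dd A,\qquad\dd\wt J=\wt U\,(\dd A+\gamma\,\dd\delta).
\]
The difference $D=\wt J-J=\Gamma+\wt U-U$ vanishes at $\ell_0$ and satisfies $\dd D=(D-\Gamma)\,\dd A+\gamma\wt U\,\dd\delta$. Hence
\begin{equation}\label{eq:balance}
\gamma\int_{\ell_0}^\ell e^{-A}\,\wt U\,\dd\delta=e^{-A(\ell)}D(\ell)+\int_{\ell_0}^\ell e^{-A}\,\Gamma\,\dd A.
\end{equation}
By \eqref{eq:density}, $\wt U-U\le K\delta/\lambda$. Together with \eqref{eq:Gamma} and $e^{-A(\ell)}+\int_{\ell_0}^\ell e^{-A}\,\dd A=1$, this bounds the right-hand side of \eqref{eq:balance} by $K\delta(\ell)(\eta(\ell)+1/\lambda)$.

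We divide by $\delta(\ell)$ and let $\ell\downarrow\ell_0$. Since $A(\ell)\to0$, $\eta(\ell)\to0$ and, by dominated convergence, $\wt U(\ell)\to U(\ell_0)$, we get
\begin{equation}\label{eq:laplace}
\gamma\int e^{-\lambda(z-f(\ell_0))}\,\mu^s_{\ell_0}(\dd z)\le\frac K\lambda.
\end{equation}

\medskip

\noindent\textbf{Step 3.} Put $x=f(\ell_0)$. As $G_s(\ell_0)<1$, \eqref{eq:support} applies to $b^{s,\ell_0}$. Thus, with positive probability, $Z$ avoids this barrier until $t_0/2$ and $Z_{t_0/2}\in(x+1,x+2)$. Such a path survives until $t_0$ if it stays above $x$. The transition density of $Z$ killed at $x$ is $p_t(z-w)(1-e^{-2(w-x)(z-x)/t})$. Therefore, for some $c>0$,
\[
\mu^s_{\ell_0}(\dd z)\ge c\,(z-x)\,\dd z\quad\text{on }(x,x+1).
\]
The left-hand side of \eqref{eq:laplace} thus stays bounded away from $0$ as $\lambda\to\infty$. Since $K$ does not depend on $\lambda$, this is a contradiction. \ep

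\medskip

\noindent\textbf{Proof of Theorem \ref{th:nobranch}. Step 1.} Let $L$, $\wh L$ be as in (a), with clocks $s$, $\wh s$. We may assume that $t_0<T$. Suppose that $\wh L_t<L_t$ for some $t$. Set $\ell_0=L_{t_0/2}$, and use Lemma \ref{le:clock} to pick $\ell_1\in(\wh L_t,L_t\wedge\wh L_{T-})$.

The clocks agree on $[0,\ell_0]$, and $s(\ell_0)=t_0/2$. Since $L_0<1$, \eqref{eq:support} gives $G_s(\ell_1)<1$. At the points of increase of $\wh s$ we have $G_{\wh s}(\ell)=\ell\le G_s(\ell)$. Proposition \ref{pr:comp} yields $\wh s(\ell_1)\le s(\ell_1)\le t$, contrary to $\wh L_t<\ell_1$. By symmetry, (a) follows.

\medskip

\noindent\textbf{Step 2.} Let $L$ be any solution on $[0,T)$, with clock $\wh s$, and suppose that $L_t<L^*_t$ for some $t>0$. Take $\ell_0=L_t$, $\ell_1\in(L_t,L^*_t\wedge L_{T-})$ and $s=\wh s\wedge t$. For $\ell\in(\ell_0,\ell_1]$ we have $G_s(\ell)=\Psi_t(\ell)\ge\ell$, and $G_s(\ell_1)<1$ by \eqref{eq:support}. As in Step 1, we get $\wh s(\ell_1)\le t$, a contradiction. This proves (b).

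\medskip

\noindent\textbf{Step 3.} In both cases of (c) we have $L^*_0=0$, so every physical solution $L$ starts from $0$. By (a), it suffices to show that $L=\ul L$ near $t=0$. Let
\[
\pi_y(r)=y\,(2\pi r^3)^{-1/2}\exp\big(-(y+\alpha r)^2/(2r)\big)
\]
be the density of the hitting time of $-y$ by $\beta$. If $b$ is a barrier and $b_t\le x<z$, the strong Markov property gives
\begin{equation}\label{eq:FP}
\begin{split}
&\PP(\tau^b\le t\,|\,Y_0=z)=\int_0^t\pi_{z-x}(r)\,\phi^b(r,t)\,\dd r,\\
&\phi^b(r,t):=\PP\big(x+\beta_{u-r}\le b_u\text{ for some }u\in[r,t]\big).
\end{split}
\end{equation}

Suppose first that $\nu((0,\eta))=0$, and let $s$ be the clock of $L$. Choose $\ell_1>0$ so small that $f(\ell_1)\le\eta/2$ and $3r+\alpha^2r^2<\eta^2/4$ for $r\le\ul s(\ell_1)$. Then $\pi_y$ is strictly increasing on $(0,\ul s(\ell_1)]$ for all $y\ge\eta/2$.

Assume that $\eps:=\max_{[0,\ell_1]}(\ul s-s)>0$, and let $\ell$ be the first maximizer. It is a point of increase of $\ul s$, and $s(\ell)>0$. Put $x=f(\ell)$, $b=b^{s,\ell}$ and $\ul b=b^{\ul s,\ell}$. Since $\ul b_{u+\eps}\ge b_u$ and $b_{s(\ell)}=x$,
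\[
\phi^{\ul b}(r+\eps,\ul s(\ell))\ge\phi^b(r,s(\ell))>0,\quad r\in[0,s(\ell)].
\]
Now \eqref{eq:FP} gives $G_{\ul s}(\ell)>G_s(\ell)$, whereas $G_{\ul s}(\ell)=\ell\le G_s(\ell)$ by Lemma \ref{le:clock}. Hence $\ul s=s$ on $[0,\ell_1]$, as required.

\medskip

\noindent\textbf{Step 4.} In the second case of (c) we localize an argument of \cite{LS20}. Let the density bound hold on $(0,\eta)$. Take $t_1\le1$ so small that $f(L_{t_1})\le\eta/3$ and $f$ is $K$-Lipschitz on $[0,L_{t_1}]$. Put
\[
d=\sup_{t\le t_1}\big(f(L_t)-f(\ul L_t)\big),\qquad M_t=\max_{r\le t}\big(f(\ul L_r)-\beta_r\big).
\]
For $t\le t_1$,
\[
L_t-\ul L_t\le\PP(M_t<Y_0\le M_t+d)\le\kappa d+\sup_{z\ge\eta}\PP(z-d\le M_t<z).
\]
For $z\ge2\eta/3$, $\PP(M_t\ge z)$ is given by \eqref{eq:FP} with $b=f(\ul L)$ and $x=\eta/3$. The derivative $\partial_y\pi_y(r)$ is bounded for $y\ge\eta/3$, $r\le1$. So the last supremum is at most $c\,t_1d$, with $c=c(\eta,\alpha)$. It follows that $d\le K(\kappa+c\,t_1)\,d$, and $d=0$ for small $t_1$. \ep

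\section{Uniqueness at the initial time}\label{se:zero}

Let $L$ be a physical solution on $[0,T)$, with clock $s$ and default time $\tau$, and put $\ell_0=\ul L_0$. Until the proof of Theorem \ref{th:unique}, we assume that $\ell_0<1$ and that $f$ is strictly increasing on $[\ell_0,\ell_2]$ for some $\ell_2\in(\ell_0,\ul L_{T-})$. Let $g:[x_0,x_2]\to[\ell_0,\ell_2]$ be the inverse of $f$ on this interval, and fix $x_1\in(x_0,x_2)$.

The barriers $f(L)$ and $f(\ul L)$ reach a point $x\in[x_0,x_2]$ at the times
\[
t_-(x):=s(g(x))\ \le\ t_+(x):=\ul s(g(x)).
\]
These functions are continuous, $t_+(x_0)=0$, and $t_+>0$ on $(x_0,x_2]$. Our aim is to show that they agree. We use the function
\[
V(t,x)=\PP(Z_{t\wedge\ul\tau}\le x).
\]
Call $h\in C^2([x_0,x_1])$ \emph{admissible} if $h>g$ and $h'>0$ on $[x_0,x_1]$, and set
\begin{equation}\label{eq:E}
\mathcal E(h)=\int_{x_0}^{x_1}\big(h(y)-g(y)\big)\exp\bigg(\int_y^{x_1}\frac{h''(x)^+}{h'(x)}\,\dd x\bigg)\dd y.
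\end{equation}

\begin{proposition}\label{pr:flux}
On $\Omega=\{(t,x):x_0<x<x_2,\ 0<t<t_+(x)\}$, the function $V$ is smooth and strictly increasing in $x$. For every admissible $h$ and almost every $x\in(x_0,x_1)$,
\begin{equation}\label{eq:flux}
\int_{t_-(x)}^{t_+(x)}\partial_x(V\wedge h)(t,x)\,\dd t\le2\,e^{2|\alpha|(x_1-x_0)}\,\mathcal E(h).
\end{equation}
\end{proposition}

The regularity of $f$ enters only through the next lemma.

\begin{lemma}\label{le:approx}
If $f$ has one of the properties (i)--(iii) of Theorem \ref{th:unique} on $[\ell_0,\ell_2]$, then there are admissible functions $h_\eps$ such that $h_\eps\to g$ uniformly and $\mathcal E(h_\eps)\to0$ as $\eps\downarrow0$.
\end{lemma}

\noindent\textbf{Proof of Proposition \ref{pr:flux}. Step 1.} We collect some properties of $V$. The stopped process has continuous paths. Hence $V$ is jointly upper semicontinuous on $[0,\infty)\times\RR$, and $t\mapsto V(t,\cdot)$ is continuous in $L^1_{loc}(\RR)$.

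Let $x\in(x_0,x_2)$ and $t\le t_+(x)$. On $\{\ul\tau<t\}$ we have $Z_{\ul\tau}<x$, so that
\begin{equation}\label{eq:V}
V(t,x)=\PP(\ul\tau<t\ \text{ or }\ Z_t\le x)=\PP(Z_t\le x)+\EE\big[\Phi(t-\ul\tau,x-Z_{\ul\tau})\,\bone_{\{\ul\tau<t\}}\big],
\end{equation}
where $\Phi(r,y)=\PP(\beta_r>y)$. Extended by $0$ to $r\le0$, $\Phi$ is smooth on $\RR\times(0,\infty)$. Its derivatives are bounded when $r$ is bounded above and $y$ is bounded away from $0$. Locally in $\Omega$, $x-Z_{\ul\tau}$ is bounded away from $0$ on $\{\ul\tau<t\}$. We may thus differentiate under the expectation. This shows that $V$ is smooth in $\Omega$, with
\begin{equation}\label{eq:heat}
\partial_tV=\mathcal AV,\qquad\mathcal A:=\tfrac12\partial_x^2-\alpha\partial_x.
\end{equation}
In $\Omega$, $\partial_xV(t,\cdot)$ is the density of $Z_t$ on $\{\ul\tau>t\}$, and the strict monotonicity follows from \eqref{eq:support}.

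Write $G_-(x)=G_s(g(x))$ and $G_+(x)=G_{\ul s}(g(x))$. The first equality in \eqref{eq:V} gives $V(t_+(x),x)=G_+(x)$. After time $t_+(x)$ the barrier $f(\ul L)$ is strictly above $x$, so $V(t,x)$ no longer changes. The same argument applies to $L$. Thus,
\begin{equation}\label{eq:frozen}
\PP(Z_{t\wedge\ul\tau}\le x)=G_+(x)\ \text{ for }t\ge t_+(x),\qquad
\PP(Z_{t\wedge\tau}\le x)=G_-(x)\ \text{ for }t\in[t_-(x),T).
\end{equation}
From $\tau\le\ul\tau$, \eqref{eq:V} and Lemma \ref{le:clock} we also get
\begin{gather}
G_-(x)\ge\max\{g(x),\,V(t_-(x),x)\},\label{eq:Gminus}\\
V(t_\pm(x),x)\le g(x)\quad\text{unless $t_\pm$ is constant near $x$}.\label{eq:contact}
\end{gather}

\medskip

\noindent\textbf{Step 2.} Let $T_1=t_+(x_1)$, and let $W$ be the density of the finite measure
\[
\EE\int_{\tau\wedge T_1}^{\ul\tau\wedge T_1}\bone_{\{Z_t\in\,\cdot\,\}}\,\dd t.
\]
Put $\Delta(x)=\PP(Z_{T_1\wedge\ul\tau}\le x)-\PP(Z_{T_1\wedge\tau}\le x)$. It\^o's formula for test functions in $C_c^\infty(\RR)$ shows that $\mathcal AW=\Delta'$ in the sense of distributions. Since $Z_t>x_0$ for $t<\ul\tau$, both $W$ and $\Delta$ vanish on $(-\infty,x_0)$. Therefore $\frac12W'-\alpha W=\Delta$ on $\RR$. In particular, $W$ has a continuous version, and by \eqref{eq:frozen},
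\begin{equation}\label{eq:W}
W(x_0)=0,\qquad\tfrac12W'-\alpha W=G_+-G_-\ \text{ on }(x_0,x_1).
\end{equation}
If $Z_t\in(x_0,x_1)$ and $t>t_-(Z_t)$, then $\tau\le t$. Consequently,
\begin{equation}\label{eq:Wlower}
W(x)\ge\int_{t_-(x)}^{t_+(x)}\partial_xV(t,x)\,\dd t\quad\text{for almost every }x\in(x_0,x_1).
\end{equation}

\medskip

\noindent\textbf{Step 3.} Let $v(t,x)=V(t,x)-h(x)$ and
\[
Q(x)=\int_{t_-(x)}^{t_+(x)}v^+(t,x)\,\dd t,\qquad m(x)=\int_{t_-(x)}^{t_+(x)}\bone_{\{v(t,x)>0\}}\,\dd t.
\]
We claim that, in the sense of distributions on $(x_0,x_1)$,
\begin{gather}
Q'(x)=\int_{t_-(x)}^{t_+(x)}\partial_xv^+(t,x)\,\dd t,\label{eq:Qprime}\\
v^+(t_+(x),x)-v^+(t_-(x),x)\le\mathcal AQ+m\,\mathcal Ah.\label{eq:Q}
\end{gather}

Both statements are local, so fix $y\in(x_0,x_1)$. For each of the two signs there are two possibilities. Either $t_\pm$ is constant near $y$, or, by \eqref{eq:contact}, $h>g$ and upper semicontinuity, $v<0$ in a neighborhood of $(t_\pm(y),y)$. Hence, for $x$ in a small interval $I$ around $y$, nothing changes in $Q$, $m$, \eqref{eq:Qprime} or \eqref{eq:Q} if we replace $t_\pm(x)$ by the constants $t_\pm(y)$. For the same reason, each point of the rectangle $R=(t_-(y),t_+(y))\times I$ lies in $\Omega$ or has a neighborhood on which $v^+=0$.

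In $\Omega$ we have $\partial_tv=\mathcal Av+\mathcal Ah$ by \eqref{eq:heat}. Approximating the positive part by smooth convex functions that vanish on $(-\infty,0]$, we obtain Kato's inequality
\[
\partial_tv^+\le\mathcal Av^++\bone_{\{v>0\}}\,\mathcal Ah
\]
in the sense of distributions on all of $R$. Test it with a non-negative function in $C_c^\infty(I)$ and integrate over time, using the continuity of $t\mapsto v^+(t,\cdot)$ in $L^1(I)$. This gives \eqref{eq:Q}. The function $\partial_xv^+=\bone_{\{v>0\}}(\partial_xV-h')$ is integrable on $R$, because $V(t,\cdot)$ is a distribution function. This gives \eqref{eq:Qprime}.

\medskip

\noindent\textbf{Step 4.} Set $\wt W=W-Q'$. Since $V-v^+=V\wedge h$, \eqref{eq:Wlower} and \eqref{eq:Qprime} imply
\begin{equation}\label{eq:Wtilde}
\wt W(x)\ge\int_{t_-(x)}^{t_+(x)}\partial_x(V\wedge h)(t,x)\,\dd t\ge h'(x)\,m(x)\ge0
\end{equation}
almost everywhere. Next, $G_+(x)=V(t_+(x),x)\le h(x)+v^+(t_+(x),x)$, while \eqref{eq:Gminus} gives $G_-(x)\ge g(x)+v^+(t_-(x),x)$. Combining these two bounds with \eqref{eq:W} and \eqref{eq:Q}, we find
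\[
\tfrac12\wt W'-\alpha\wt W\le h-g+m\,\big(\tfrac12h''-\alpha h'\big).
\]
By \eqref{eq:Wtilde}, it follows that, in the sense of distributions,
\[
\wt W'\le2(h-g)+\Big(\frac{(h'')^+}{h'}+2|\alpha|\Big)\wt W.
\]

Finally, $V(0,x_0)=\ell_0<h(x_0)$, so $v<0$ near $(0,x_0)$. Hence $Q$ vanishes near $x_0$, and $\wt W(x_0+)=W(x_0)=0$. Multiplying the last inequality by the integrating factor, we obtain $\wt W\le2e^{2|\alpha|(x_1-x_0)}\mathcal E(h)$ almost everywhere. In view of \eqref{eq:Wtilde}, this proves \eqref{eq:flux}. \ep

\medskip

\noindent\textbf{Proof of Lemma \ref{le:approx}.} Fix a probability density $\varphi\in C_c^\infty((0,1))$, and let $\eps<x_2-x_1$. For a non-decreasing $C^2$ function $r:[x_0,x_1]\to(0,\eps]$, put
\[
h(x)=\int_0^1g\big(x+r(x)z\big)\,\varphi(z)\,\dd z.
\]
Since $g$ is continuous and strictly increasing, $h$ is admissible, and $h\to g$ uniformly as $\eps\downarrow0$.

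In cases (i) and (ii) we take $r\equiv\eps$. In case (i), $h$ is concave, so $\mathcal E(h)=\int(h-g)\to0$. In case (ii), $g$ and $h$ are convex. Then $g(x+\eps z)-g(x)\le\eps g'(x+\eps z)$, which gives $h-g\le\eps h'$ and
\[
\mathcal E(h)=h'(x_1)\int_{x_0}^{x_1}\frac{h-g}{h'}\,\dd y\le\eps\,(x_1-x_0)\,h'(x_1)\longrightarrow0.
\]

In case (iii), $g'$ is bounded below by some $c_0>0$ and is $\omega$-continuous. Replace $\omega$ by a large multiple of $\int_0^1\omega(u\,\cdot)\,\dd u$, which is a comparable modulus. We may then assume that $\omega\in C^1((0,\infty))$ and $|g'(x)-g'(y)|\le\omega(|x-y|)$. For a constant $K\ge1$ chosen below, let $r$ solve
\[
r'=K\omega(r),\qquad r(x_1)=\eps.
\]
Osgood's condition guarantees that $r$ stays positive on $[x_0,x_1]$. Take $\eps$ so small that $K^2\omega(\eps)\le1$. By concavity $\omega'(r)\le\omega(r)/r$, and so $0<r'\le1$ and $0\le r''\le\omega(r)/r$. We have
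\[
h'(x)=A_0(x,r(x))+r'(x)A_1(x,r(x))\ge c_0,\qquad A_j(x,r):=\int_0^1g'(x+rz)\,z^j\varphi(z)\,\dd z.
\]
Moving the derivatives onto the kernel, we get
\[
\partial_xA_j(x,r)=-\frac1r\int_0^1\big(g'(x+rz)-g'(x)\big)\,\big(z^j\varphi(z)\big)'\,\dd z,\qquad\partial_rA_j=\partial_xA_{j+1}.
\]
Hence $|h''|\le c_1\omega(r)/r$, where $c_1$ depends only on $\varphi$ and $\|g'\|_\infty$. With $K=1\vee(c_1/c_0)$ we obtain $(h'')^+/h'\le r'/r$. Since $h-g\le\|g'\|_\infty\,r$,
\[
\mathcal E(h)\le\|g'\|_\infty\int_{x_0}^{x_1}r(y)\,\frac{r(x_1)}{r(y)}\,\dd y=\eps\,(x_1-x_0)\,\|g'\|_\infty.
\]
The right-hand side tends to $0$ with $\eps$. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{th:unique}.} By Theorem \ref{th:nobranch}(a), it is enough to show that $L=\ul L$ near $t=0$. This is clear if $\ell_0=1$. Otherwise, each of (i)--(iii) implies that $f$ is either constant or strictly increasing on some interval $[\ell_0,\ell_2]$.

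If $f$ is constant there, then $\Psi_0(\ell)=\ell_0<\ell$ for $\ell\in(\ell_0,\ell_2]$. Hence $L_0=\ell_0$, both barriers equal $f(\ell_0)$ for a while, and $L=\ul L$ during that time.

Let $f$ be strictly increasing there, and suppose that $t_-<t_+$ somewhere in $(x_0,x_1)$. Then the region strictly between the two graphs contains a non-degenerate rectangle $[t',t'']\times[y',y'']$. The integrand in \eqref{eq:flux} is non-negative. We integrate it over this rectangle, with $h=h_\eps$ from Lemma \ref{le:approx}, and let $\eps\downarrow0$ to get
\[
\int_{t'}^{t''}\big(V(t,y'')\wedge g(y'')-V(t,y')\wedge g(y')\big)\,\dd t\le0.
\]
This is impossible, because $V(t,\cdot)$ and $g$ are strictly increasing on $[y',y'']$. Thus $s=\ul s$ on $[0,g(x_1)]$, and $L=\ul L$ on $[0,t_+(x_1))$.

For the last assertion, note that $\Psi_0(L^*_0)\ge L^*_0$ by monotonicity. So Lemma \ref{le:exist}(b) applies to $a\equiv f(L^*_0)$ and gives a physical solution whose initial value is at least $L^*_0$. By uniqueness, this solution is $\ul L$. \ep

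\begin{rmk}
If $\ul L$ is continuous on some interval $(0,\eps)$, then $G_+=g\le G_-$ near $x_0$. In that case \eqref{eq:W} and \eqref{eq:Wlower} already force $t_-=t_+$ near $x_0$. Hence, for any strictly increasing $f$, uniqueness can fail only if the jumps of $\ul L$ accumulate at time zero. For linear $f$, $\alpha=0$ and bounded densities, this is \cite[Theorem 3.1]{BH}.
\end{rmk}

\section{Examples of non-uniqueness}\label{se:examples}

In this section we prove Theorem \ref{th:sharp}. In each part we construct $f$ and $\nu$ with $L^*_0=0$, and barriers $a$, $b$ with $a_0=b_0=0$, such that
\begin{equation}\label{eq:subsuper}
a_t\le f\big(\PP(\tau^a<t)\big),\qquad f\big(\PP(\tau^b\le t)\big)\le b_t\qquad\text{for all small }t>0,
\end{equation}
and yet $b_t<a_t$ along a sequence $t\downarrow0$. Lemma \ref{le:exist} then provides physical solutions $\ul L$ and $L$ with $f(\ul L)\le b$ and $f(L)\ge a$ near $0$. They are distinct. Both start from $L^*_0=0$, and both satisfy the jump condition with equality by Theorem \ref{th:nobranch}(b).

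\medskip

\noindent\textbf{Proof of Theorem \ref{th:sharp}(a). Step 1.} We first construct $\nu$. Its distribution function is a small oscillating perturbation of $x$ near $0$. Fix $\psi\in C_c^\infty((0,1))$ with $\psi''(1/4)=2$ and $\psi''=-2$ on $[1/2,3/4]$. For a small $r_0>0$, define
\[
r_{n+1}=r_n\big(1-\tfrac1{32}\,\omega(r_n)\big),\qquad t_n=r_n^4,\qquad\kappa_n=\frac{\omega(r_n)}{r_n},\qquad e_n=\kappa_nt_n=\omega(r_n)\,r_n^3.
\]
Then $r_n\downarrow0$, $e_n\downarrow0$ and $t_{n+1}/t_n\to1$. Since $\omega$ is not Osgood, $\kappa_n\to\infty$ and
\[
x_n:=\sum_{k\ge n}r_k=32\sum_{k\ge n}\frac{r_k-r_{k+1}}{\omega(r_k)}\le32\int_0^{r_n}\frac{\dd r}{\omega(r)}<\infty.
\]
We take $r_0$ so small that $x_0\le1/2$ and $\omega(r_0)(1+\|\psi'\|_\infty)\le1/2$. On $I_n=[x_{n+1},x_n]$ we use the coordinate $\xi=(x-x_{n+1})/r_n\in[0,1]$.

Let $H$ be a smooth function with $0\le H'\le1$, $H(x)=x$ for $x\le1/2$, and $H(x)=1$ for $x\ge2$. Put
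\[
F(x)=H(x)+\sum_{n\ge0}r_n\,\omega(r_n)\,\psi\Big(\frac{x-x_{n+1}}{r_n}\Big),\quad x\in\RR.
\]
Then $F\in C^1(\RR)$ and $0\le F'\le3/2$. For $x,y\in I_n$, the concavity of $\omega$ gives
\[
|F'(x)-F'(y)|\le\|\psi''\|_\infty\,\kappa_n|x-y|\le\|\psi''\|_\infty\,\omega(|x-y|).
\]
Since $F'-H'$ vanishes at every $x_n$ and outside $(0,x_0)$, $F'$ is $\omega$-continuous on $\RR$. We let $\nu$ be the law with distribution function $F^+$.

Uniformly over $x\in I_n$ with $\xi\in[1/4,3/4]$ and over $t\in[0,2t_n]$,
\begin{equation}\label{eq:taylor}
\EE\big[F(x-\beta_t)\big]=F(x)+\tfrac t2\,\kappa_n\,\psi''(\xi)+o(e_n),\quad n\to\infty,
\end{equation}
and the same holds with $F^+$ on the left. To see this, expand $F$ to second order at $x$. The drift contributes $O(t_n)=o(e_n)$. On $\{|\beta_t|\le r_n/4\}$ the argument stays in $I_n$, and the remainder contributes $O(\kappa_nr_n^{-1}t_n^{3/2})=O(e_nr_n)$. On the complementary event the contribution of the remainder is smaller than any power of $r_n$, because $\sqrt{t_n}=r_n^2$ and $F$, $F^+$ are Lipschitz.

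\medskip

\noindent\textbf{Step 2.} Next, we construct $f$ and $a$. Let $\rho(0)=0$ and
\[
\rho(x)=r_{n+1}^2+(r_n^2-r_{n+1}^2)(3\xi^2-2\xi^3),\quad x\in I_n.
\]
This function is strictly increasing and $C^1$ on $[0,x_0]$, with $\rho'(0)=0$. Its derivative is Lipschitz, since $|\rho''|\le6$ on each $I_n$. Define
\[
g(x)=\EE\big[F(x-\beta_{\rho(x)^2})\big]=\EE\big[F\big(x-\alpha\rho(x)^2-\rho(x)B_1\big)\big].
\]
Then
\[
g'(x)=\EE\big[F'(x-\alpha\rho^2-\rho B_1)\,(1-2\alpha\rho\rho'-\rho'B_1)\big].
\]
Since $\omega(cr)\le c\,\omega(r)$ for $c\ge1$, $g'$ is $\omega$-continuous. Also $g(0)=0$ and $g'(0)=1$. Choose $\bar x>0$ so small that $g'\ge1/2$ and $g<1$ on $[0,\bar x]$, and redefine $g$ beyond $\bar x$ as the affine function with slope $g'(\bar x)$ that continues it. Then $f:=g^{-1}$ has a positive $\omega$-continuous derivative on $[0,1]$.

On $I_n$ we have $\rho^2=t_n(1+o(1))$. Hence \eqref{eq:taylor} yields
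\begin{equation}\label{eq:gexp}
g(x)=F(x)+\tfrac12\,e_n\,\psi''(\xi)+o(e_n),\quad x\in I_n,\;\;\xi\in[1/4,3/4].
\end{equation}
At $\xi=1/4$ this gives $\Psi_0(g(x))=F(x)<g(x)$ for large $n$. Therefore $L^*_0=0$.

Let $a$ be the inverse function of $\rho^2$, kept constant once it reaches $\bar x$. As $a$ is continuous, for small $t>0$ we have
\[
\PP(\tau^a<t)\ge\PP(Z_t<a_t)=\EE\big[F^+(a_t-\beta_t)\big]\ge g(a_t).
\]
This is the first inequality in \eqref{eq:subsuper}.

\medskip

\noindent\textbf{Step 3.} The barrier $b$ visits only intervals on which $F$ is strictly concave, and jumps over the rest. Precisely, during $[2t_{n+1},2t_n)$ it moves at constant speed through the part of $I_n$ where $\xi\in[1/2,3/4)$. We set $b_t=x_0$ for $t\ge2t_0$.

Since $t_n-t_{n+1}\le\frac18\omega(r_n)t_n$, the speed in $I_n$ is
\[
\frac{r_n}{8(t_n-t_{n+1})}\ge\frac1{e_n}.
\]
Let $t\in[2t_{n+1},2t_n)$ and $x=b_t$. The sequence $e_n$ decreases, so $b_{t-u}\le x-u/e_n$ for $u\in[0,t]$. Hence
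\[
\max_{u\le t}\,(b_u-\beta_u)\le x-\beta_t+R,\qquad R:=\max_{u\le t}\big(\beta_t-\beta_{t-u}-u/e_n\big).
\]
The all-time maximum of a Brownian motion with drift $-v<0$ has mean $1/(2v)$. Thus $\EE[R]\le e_n/2+o(e_n)$. Since $F^+$ is Lipschitz with constant $3/2$, \eqref{eq:taylor} gives
\[
\PP(\tau^b\le t)\le\EE\big[F^+(x-\beta_t)\big]+\tfrac32\,\EE[R]\le F(x)-2e_n+\tfrac34\,e_n+o(e_n).
\]
By \eqref{eq:gexp}, $g(x)=F(x)-e_n+o(e_n)$. So $\PP(\tau^b\le t)\le g(b_t)$ for large $n$, which is the second inequality in \eqref{eq:subsuper}. Finally, $b_{t_n}<x_n=a_{t_n}$ for large $n$. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{th:sharp}(b).} The function $P(q)=\PP(\min_{1\le u\le q}B_u\le0)$, $q>1$, is strictly increasing. Fix $P(5)<p_1<p_2<P(6)$ and a smooth non-decreasing function $\chi$ with $\chi=1$ on $[0,p_1]$ and $\chi=2$ on $[p_2,1]$. Let $m_n=\frac1n-\frac1{n+1}$. Set $f(0)=0$ and
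\[
f(\ell)=2^{-n}\chi(\xi)+e^{-2/\ell}\quad\text{for }\ \ell=\tfrac1{n+1}+\xi\,m_n,\;\;\xi\in[0,1],\;\;n\ge1.
\]
The pieces fit together smoothly, and $2^{-n}m_n^{-k}\to0$ for every $k$. Hence $f\in C^\infty([0,1])$, and $f'>0$ on $(0,1]$.

Let $\nu$ spread the mass $m_n$ uniformly over $J_n=[2^{-n}+3^{-n},\,2^{-n}+2\cdot3^{-n}]$, for each $n\ge1$. At $\ell=\frac1{n+1}+p_1m_n$ we have $f(\ell)<2^{-n}+3^{-n}$, so that $\Psi_0(\ell)\le\frac1{n+1}<\ell$. Thus $L^*_0=0$.

Near $t=0$, define
\[
a_t=2^{-n}\ \text{ on }[6^{-n-1},6^{-n}),\qquad b_t=2^{-n}+3^{-n}\ \text{ on }[5^{-n-1},5^{-n}).
\]
Let $(\tau,q)$ stand for either $(\tau^a,6)$ or $(\tau^b,5)$. We claim that
\begin{equation}\label{eq:stair}
\PP(\tau<q^{-n})=\tfrac1{n+1}+\big(P(q)+o(1)\big)\,m_n.
\end{equation}
Since $q>4$, the event $\{\max_{t\le q^{-n}}|\beta_t|\le2^{-n-2}\}$ has probability $1-o(m_n)$. On this event, for large $n$, a path starting in $J_k$ has $\tau\le q^{-n-1}$ if $k>n$, has $\tau\ge q^{-n}$ if $k<n$, and has $\tau\ge q^{-n-1}$ if $k=n$. Since $3^{-n}=o(q^{-n/2})$, Brownian scaling shows that a path starting in $J_n$ is at or below the barrier at some time in $[q^{-n-1},q^{-n})$ with probability $P(q)+o(1)$. This proves \eqref{eq:stair}.

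For large $n$ and $t\in[5^{-n-1},5^{-n})$, it follows that
\[
f\big(\PP(\tau^b\le t)\big)\le f\big(\tfrac1{n+1}+p_1m_n\big)\le b_t.
\]
For large $n$ and $t\in[6^{-n-1},6^{-n})$, we use \eqref{eq:stair} with $n+1$ in place of $n$ to get
\[
f\big(\PP(\tau^a<t)\big)\ge f\big(\tfrac1{n+2}+p_2m_{n+1}\big)\ge2^{-n}=a_t.
\]
So \eqref{eq:subsuper} holds. At $t=6^{-n-1}$ we have $b_t\le2^{-n-1}+3^{-n-1}<a_t$. \ep

\section{Convergence of the finite-particle systems}\label{se:particles}

It remains to prove Theorem \ref{th:chaos}. We regard $\tau^b$ as a function on $C([0,\infty))$, with the topology of locally uniform convergence, and write $\mathbf P$ for the law of $Z$. The following lemma is a version of the crossing argument of \cite{DIRTb}.

\begin{lemma}\label{le:crossing}
For every barrier $b$ there is a set of paths of full $\mathbf P$-measure with the following property. If $w$ belongs to this set, $w^N\to w$, and barriers $b^N$ converge to $b$ on a dense set of times, then $\tau^{b^N}(w^N)\to\tau^b(w)$.
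\end{lemma}

\noindent\textbf{Proof.} Suppose that $r_N:=\tau^{b^N}(w^N)$ tends to $r<\infty$ along a subsequence. By monotonicity and right-continuity, $w_r\le\limsup b^N_{r_N}\le b_r$ along it. Hence $\liminf r_N\ge\tau^b(w)$.

By the strong Markov property, almost every path with $\tau:=\tau^b(w)<\infty$ admits times $r>\tau$, arbitrarily close to $\tau$, with $w_r<w_\tau$. Such times form an open set, so we may choose them with $b^N_r\to b_r$. Since $w_r<w_\tau\le b_r$, we get $r_N\le r$ for large $N$. Hence $\limsup r_N\le\tau^b(w)$. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{th:chaos}.} Almost surely, $\mathbf P^N:=\frac1N\sum_{i=1}^N\delta_{Z^i}$ converges weakly to $\mathbf P$. We fix an outcome for which it does, and put $b^N=f(L^N)$. By \eqref{eq:cascade},
\[
\tau^{i,N}=\tau^{b^N}(Z^i),\qquad L^N_t=\mathbf P^N(\tau^{b^N}\le t).
\]
Moreover,
\begin{equation}\label{eq:physN}
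\mathbf P^N\big(\tau^{b^N\wedge f(\ell)}\le t\big)=\Psi^N_t(\ell)\ge\ell,\quad\ell\in[L^N_{t-},L^N_t].
\end{equation}
Indeed, $\Psi^N_t$ is non-decreasing and at least $L^N_{t-}$, and $\Psi^N_t(k/N)\ge(k+1)/N$ whenever $L^N_{t-}\le k/N<L^N_t$.

By Helly's theorem, every subsequence of $(L^N)$ has a further subsequence that converges to a non-decreasing right-continuous function $\wh L$ at its positive continuity points. We pass to such a subsequence and put $b=f(\wh L)$.

We use the extended continuous mapping theorem \cite[Theorem 4.27]{Ka}. It states that if $\mathbf P^N\to\mathbf P$ weakly, and measurable maps satisfy $\Phi_N(w^N)\to\Phi(w)$ for $\mathbf P$-almost every $w$ and all $w^N\to w$, then $\mathbf P^N\circ\Phi_N^{-1}\to\mathbf P\circ\Phi^{-1}$ weakly. By Lemma \ref{le:crossing}, the law of $(w,\tau^{b^N}(w))$ under $\mathbf P^N$ therefore converges to the law of $(Z,\tau^b)$. In particular, $\wh L_t=\PP(\tau^b\le t)$ on a dense set of times, and hence everywhere. So $\wh L$ is a solution.

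Let $\wh L_{t-}<\ell<\wh L_t$, and let $u_N=\inf\{u:L^N_u\ge\ell\}$. Then $\limsup u_N\le t$, and \eqref{eq:physN} holds at time $u_N$. The preceding argument, applied to the barriers $b^N\wedge f(\ell)$, and the portmanteau theorem give $\PP(\tau^{b\wedge f(\ell)}\le t')\ge\ell$ for every $t'>t$. Letting $t'\downarrow t$, we get $\Psi_t(\ell)\ge\ell$ for the solution $\wh L$.

Thus $\wh L$ is physical, and $\wh L=L$. Since the subsequence was arbitrary, (a) and (b) follow. Part (c) follows from (a) and Lemma \ref{le:crossing} with $w^N=w=Z^i$. \ep

\begin{thebibliography}{DIRT15b}

\bibitem[BGTZ20]{BGTZ} E. Bayraktar, G. Guo, W. Tang, and Y. Zhang, \emph{McKean--Vlasov equations involving hitting times: blow-ups and global solvability}, arXiv:2010.14646.

\bibitem[BH26]{BH} T. Blore and B. Hambly, \emph{A transform approach to the supercooled Stefan problem}, arXiv:2609.24297.

\bibitem[CRS23]{CRS} C. Cuchiero, S. Rigger, and S. Svaluto-Ferro, \emph{Propagation of minimality in the supercooled Stefan problem}, Ann. Appl. Probab. \textbf{33} (2023); arXiv:2010.03580.

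\bibitem[DIRT15a]{DIRTa} F. Delarue, J. Inglis, S. Rubenthaler, and E. Tanr\'e, \emph{Global solvability of a networked integrate-and-fire model of McKean--Vlasov type}, Ann. Appl. Probab. \textbf{25} (2015), 2096--2133.

\bibitem[DIRT15b]{DIRTb} F. Delarue, J. Inglis, S. Rubenthaler, and E. Tanr\'e, \emph{Particle systems with a singular mean-field self-excitation. Application to neuronal networks}, Stochastic Process. Appl. \textbf{125} (2015), 2451--2492.

\bibitem[DNS22]{DNS} F. Delarue, S. Nadtochiy, and M. Shkolnikov, \emph{Global solutions to the supercooled Stefan problem with blow-ups: regularity and uniqueness}, Probab. Math. Phys. \textbf{3} (2022); arXiv:1902.05174.

\bibitem[HLS19]{HLS} B. Hambly, S. Ledger, and A. S{\o}jmark, \emph{A McKean--Vlasov equation with positive feedback and blow-ups}, Ann. Appl. Probab. \textbf{29} (2019), 2338--2373.

\bibitem[Kal02]{Ka} O. Kallenberg, \emph{Foundations of modern probability}, 2nd ed., Springer, New York, 2002.

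\bibitem[LS20]{LS20} S. Ledger and A. S{\o}jmark, \emph{Uniqueness for contagious McKean--Vlasov systems in the weak feedback regime}, Bull. Lond. Math. Soc. \textbf{52} (2020); arXiv:1811.12356.

\bibitem[LS24]{LS24} S. Ledger and A. S{\o}jmark, \emph{The supercooled Stefan problem with transport noise: weak solutions and blow-up}, preprint, 2024.

\bibitem[Mun25]{Mu} S. Munoz, \emph{Free boundary regularity and well-posedness of physical solutions to the supercooled Stefan problem}, arXiv:2506.18741.

\bibitem[MS23]{MS} S. Mustapha and M. Shkolnikov, \emph{Well-posedness of the supercooled Stefan problem with oscillatory initial conditions}, arXiv:2302.13097.

\bibitem[NS19]{NS19} S. Nadtochiy and M. Shkolnikov, \emph{Particle systems with singular interaction through hitting times: application in systemic risk modeling}, Ann. Appl. Probab. \textbf{29} (2019), 89--129. Statement numbers refer to arXiv:1705.00691 (May 2017).

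\bibitem[NS20]{NS20} S. Nadtochiy and M. Shkolnikov, \emph{Mean field systems on networks, with singular interaction through hitting times}, Ann. Probab. \textbf{48} (2020), 1520--1556.

\end{thebibliography}

\end{document}
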